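\documentclass[11pt,leqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ass}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
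\newtheorem{remark}[theorem]{Remark}

\title{Exponentially slow motion of interacting spiral waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study patterns formed by finitely many spiral waves of a reaction-diffusion
system on a large torus or a large bounded planar domain. We assume spectral
stability of the wave train, of the single spiral, and of the straight sinks at
which wave trains meet. We then construct an invariant manifold, parametrized by
the positions and phases of the spirals, on which the drift is exponentially small
in the size of the domain. It attracts an $L^\infty$ neighborhood whose radius is
independent of that size. The main step is a linear estimate based on local
Floquet transformation and an approximate maximum principle. The hypotheses on
wave trains and sinks are verified for long waves of the Ginzburg--Landau equation.
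\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An oscillatory or excitable medium containing several spiral waves organizes
itself into cells, one for each spiral, separated by thin curved walls at which
the emitted waves annihilate \cite{BHO,AK}. Formal asymptotics predict that
distant cores feel each other, and the boundary, only through exponentially weak
forces \cite{AKW,AK}; see also \cite{ACW1,ACW2,DC}. Sandstede and Scheel
\cite[\S12.3]{SS2} list the rigorous version of this picture as an open problem:
to find a slow manifold, parametrized by the positions and rotational phases of
the spirals, with exponentially slow dynamics.

In this paper we construct such a manifold for general reaction-diffusion systems
on large tori and large bounded domains, assuming spectral stability of the pieces
of the pattern. We show also that its basin of attraction does not shrink as the
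domain grows. Inside each cell the pattern is a large-amplitude modulation of a
plane wave. We treat it by the idea of M\'etivier and Zumbrun \cite{MZ}: freeze the
local wave vector, remove the oscillations by a Floquet transformation, and patch
the resulting local estimates into one that is uniform in the scale.

\medskip
{\bf Notation.} Constants $C,c>0$ are independent of $\eps$, of time, and of the
parameter $q$ below, and $\eps$ is always taken sufficiently small. We write
$a\asymp b$ for $cb\le a\le Cb$. For parabolic systems with bounded coefficients we
use freely Gaussian bounds on bounded time intervals and local regularity
estimates up to the boundary. These hold uniformly in $\eps$.

\subsection{Wave trains and spirals}
Consider
\begin{equation}\label{rd}
\partial_tu=D\Delta u+f(u),\qquad u\in\R^n,\quad x\in\Omega^\eps:=\eps^{-1}\Omega,
\end{equation}
with $D$ positive diagonal and $f$ smooth. Here $\Omega$ is either a flat
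two-dimensional torus or a smooth bounded domain in $\R^2$. In the second case we
impose Neumann conditions. Our hypotheses concern solutions of the same equation on
the plane or a half-plane. We scale $x$ so that the emitted waves have wave number one.

\begin{ass}\label{a:wave}
There are $\omega\ne0$ and a nonconstant $2\pi$-periodic solution $p$ of
$Dp''+\omega p'+f(p)=0$. The Floquet--Bloch operators
\[
L(\nu)=D\big((\partial_\theta+\nu_1)^2+\nu_2^2\big)+\omega\partial_\theta+f'(p),
\qquad \nu\in\mathbb C^2,
\]
on $L^2(\R/2\pi\mathbb Z)$ have the following properties.

(i) The only imaginary eigenvalue of $L(0)$ is $0$, and it is algebraically simple.

(ii) $\operatorname{Re}\operatorname{spec}L(i\xi)\le-c|\xi|^2$ for
$\xi\in\cB:=[-\frac12,\frac12]\times\R$.

(iii) The eigenvalue $\lambda(\nu)$ of $L(\nu)$ near $0$ satisfies
$c_g:=-\partial_{\nu_1}\lambda(0)>0$.
\end{ass}

Thus, for every unit vector $e$, the \emph{plane wave} $p(e\cdot x-\omega t+\sigma)$
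is diffusively stable and has group velocity $c_ge$. Put $T_*=2\pi/|\omega|$.

\begin{ass}\label{a:spiral}
There is a smooth solution on $\R^2$ of the form $u_*(r,\varphi-\omega t)$, in polar
coordinates, such that for some $\beta\in\R$
\begin{equation}\label{far}
u_*(r,\varphi)=p(r+\beta\log r+\varphi)+O(1/r)\qquad(r\to\infty).
\end{equation}
For some $\eta_0>0$, let $\Phi_*$ be the time-$T_*$ map of the linearized equation,
acting on continuous functions that are $O(e^{\eta_0|x|})$. Then $\Phi_*$ has no
eigenvalue $\varsigma\neq1$ with $|\varsigma|\ge1$, and $\ker(\Phi_*-1)^2$ is spanned by
$\partial_{x_1}u_*$, $\partial_{x_2}u_*$ and $\partial_\varphi u_*$.
\end{ass}

Condition \eqref{far} is the leading part of the far-field expansion in \cite{SS2}.
The spectral condition expresses, for the period map, that the only nondecaying
eigenmodes are those due to Euclidean symmetry; see \cite{Ba,SS2} for numerical
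evidence.

\subsection{Configurations and sinks}
Fix $N\ge1$ and chiralities $m_1,\dots,m_N\in\{\pm1\}$, with $\sum m_j=0$ if $\Omega$ is
a torus. A \emph{configuration} is a list $Q=(A_j,B_j)_{j=1}^N$ of centers
$A_j\in\Omega$ and numbers $B_j\in\R$. On a torus we work in the covering plane, and let
$j$ run also over the lattice translates of the centers. For $X\in\overline\Omega$ put
\[
d_j(X)=|X-A_j|+B_j,\qquad e_j=\nabla d_j,\qquad G_j=d_j-\min_id_i .
\]
If $\Omega$ has a boundary we add the index $0$, with $G_0=\dist(\cdot,\partial\Omega)$
and $e_0=\nabla G_0$ near $\partial\Omega$. The letter $j$ never denotes the index $0$.
The \emph{cells} and \emph{walls} are
\[
\Omega_j=\{G_j=0\},\qquad \Sigma=\{X:|I(X)|\ge2\},\qquad\text{where }
I(X)=\{i:G_i(X)=0\}.
\]
So $\Sigma$ consists of $\partial\Omega$ and of the hyperbolic arcs of a weighted
Voronoi diagram.

\begin{definition}
$Q$ is \emph{admissible} if, for every $j$, we have $I(A_j)=\{j\}$ and
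$e_j\cdot e_0<0$ on $\Omega_j\cap\partial\Omega$.
\end{definition}

For example, on a torus or in a convex domain, any distinct centers with equal $B_j$
are admissible. We fix an admissible configuration $\bar Q$.

At a point of $\Sigma$, several plane waves meet each other or the boundary. The
straight models for this are \emph{sinks}. For a set $I$ of indices let
$I^+=I\setminus\{0\}$. For $\theta\in\R^I$, with $\theta_0\ge0$ if $0\in I$, define the gaps
\[
g_0=\theta_0,\qquad g_j=\theta_j-\min_{i\in I^+}\theta_i\quad(j\in I^+),
\]
and let $g_*$ be the second smallest gap, counted with multiplicity.

\begin{ass}\label{a:sink}
Let $I^+\neq\emptyset$ and $I\subset I(X)$ for some point $X$ of the walls of $\bar Q$.
There is a function $S_I(e;\theta)$, smooth and bounded with all derivatives, defined
for all $\theta$ as above and for all tuples $e$ of unit vectors near the tuples
$(e_i(X))_{i\in I}$ occurring at such points. It has the following properties.

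(i) $S_{\{j\}}=p(\theta_j)$. Adding $2\pi$ to all $\theta_j$, $j\in I^+$, does not change
$S_I$. If $i\in I$ and $I^+\neq\{i\}$, then $|S_I-S_{I\setminus\{i\}}|\le Ce^{-cg_i}$.

(ii) For all constants $\sigma_i$, the substitution
\begin{equation}\label{affine}
\theta_j=e_j\cdot x-\omega t+\sigma_j,\qquad \theta_0=e_0\cdot x+\sigma_0
\end{equation}
turns $S_I$ into a solution on $\R^2$ or, if $0\in I$, a solution on $\{\theta_0>0\}$ with
Neumann conditions.

(iii) If $|I|\ge2$, the linearization about this solution has no solution $z\ne0$ with
$z(t+T_*)=\varsigma z(t)$, $|\varsigma|\ge1$, and $z(0)=O(e^{-\eta g_*})$ for some $\eta>0$.

On a torus, the same $S_I$ is used for all lattice translates of $I$.
\end{ass}

\begin{remark}\label{r:gl}
Generically the sinks needed are straight walls, triple junctions, boundary layers, and
walls ending on the boundary. For $N=1$ only boundary layers occur. Condition (iii) is
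the planar form of spectral stability of sinks in weighted spaces \cite{SS1}. It allows
the phase modes $\partial_{\theta_j}S_I$, since they do not decay.

In Appendix \ref{s:gl} we prove Assumptions \ref{a:wave} and \ref{a:sink}, for every
admissible $\bar Q$, for the Ginzburg--Landau equation
\begin{equation}\label{gl}
\partial_tu=\Delta u+(1+i\alpha)(1-|u|^2)u,\qquad0<\alpha\le1,
\end{equation}
and wave numbers $k\ll\alpha$. For small $\alpha$, the spirals of \eqref{gl} have $k$
exponentially small in $1/\alpha$ \cite{ABS}. For them only Assumption \ref{a:spiral},
on the single spiral, remains a hypothesis.
\end{remark}

In the variables of \eqref{rd} we use $q=(a_j,b_j)_{j=1}^N=Q/\eps$, and we write
$\Omega_j^\eps$, $\Sigma^\eps$ for the dilated cells and walls. With polar coordinates
$(r_j,\varphi_j)$ about $a_j$, the $j$th spiral is
\[
V_j(x)=u_*(r_j,m_j\varphi_j+b_j).
\]
Let $\one\in\R^{3N}$ have all $a_j=0$ and all $b_j=1$. Free rotation of the spirals is
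then $\dot q=-\omega\one$. For a small fixed $\mathsf r>0$ put
\[
\cQ_l=\{q:\dist(\eps q,\bar Q+\R\one)\le l\,\mathsf r\},\qquad l=1,2,3.
\]
Assumptions \ref{a:wave}, \ref{a:spiral} and \ref{a:sink} are in force in the three
theorems below. The first, proved in Section \ref{s:asym}, provides approximate solutions.

\begin{theorem}\label{t:approx}
For $\mathsf r$ small and $q\in\cQ_3$ there are smooth functions $U_q=U_{q+2\pi\one}$ on
$\Omega^\eps$, satisfying the boundary conditions and with uniformly bounded derivatives in
$(x,q)$, such that
\begin{equation}\label{UV}
|U_q-V_j|\le Ce^{-c\dist(x,\Sigma^\eps)}\quad\text{in }\Omega_j^\eps.
\end{equation}
The residual $\cR_q=D\Delta U_q+f(U_q)+\omega\,\partial_qU_q\one$ satisfies
\begin{equation}\label{res}
|\cR_q|+|\partial_q\cR_q|\le C\eps^{1/2}e^{-c\dist(x,\Sigma^\eps)}.
\end{equation}
\end{theorem}

\subsection{Linear estimates and nonlinear validation}
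Our main linear result says that a perturbation is controlled everywhere by its initial
values and its values at the cores. It is not amplified on its way across a cell of size
$1/\eps$. The proof is in Section \ref{s:lin}.

\begin{theorem}\label{t:lin}
There are $\delta_*,R_*,C>0$ with the following property. Let $q\in\cQ_3$, and let $u$ solve
\eqref{rd} on an interval $[0,t_1]$ with $\|u(t)-U_{q-\omega t\one}\|_\infty\le\delta_*$.
Then every solution of
\begin{equation}\label{lin}
\partial_tw=D\Delta w+f'(u)w
\end{equation}
with the same boundary conditions satisfies
\[
\sup_{[0,t_1]\times\Omega^\eps}|w|\le C\|w(0)\|_\infty
+C\max_j\sup_{[0,t_1]\times B(a_j,R_*)}|w| .
\]
\end{theorem}

From this and a weighted estimate we deduce our main result in Section \ref{s:nonlin}.

\begin{theorem}\label{t:main}
There are $\delta_0,c,C>0$ such that, for all small $\eps$, there are Lipschitz maps
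$q\mapsto\cU_q\in C(\overline{\Omega^\eps})$ and $q\mapsto Y(q)\in\R^{3N}$ on $\cQ_2$,
invariant under $q\mapsto q+2\pi\one$, with the following properties.

(i) (Shape.) The map $q\mapsto\cU_q$ is locally bi-Lipschitz, and
$|\cU_q-U_q|\le C\eps^{1/2}e^{-c\dist(x,\Sigma^\eps)}$.

(ii) (Slow motion.) If $\dot q=-\omega\one+Y(q)$, then $\cU_{q(t)}$ is an exact solution of
\eqref{rd}. Moreover
\[
\sup|Y|+\operatorname{Lip}Y\le Ce^{-c/\eps}.
\]

(iii) (Uniform attraction.) Let $q_0\in\cQ_1$, and let $u_0\in C(\overline{\Omega^\eps})$ satisfy
$\delta:=\|u_0-\cU_{q_0}\|_\infty\le\delta_0$. There is a curve $q(t)$ with $q(0)=q_0$, whose
exit time from $\cQ_2$ lies in $[e^{c/\eps},\infty]$, such that up to that time the solution
$u$ of \eqref{rd} with data $u_0$ exists and
\[
\|u(t)-\cU_{q(t)}\|_\infty\le C\delta\min\{1,e^{C/\eps-ct}\},\qquad
|\dot q+\omega\one-Y(q)|\le C\delta e^{-ct}.
\]
\end{theorem}

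\subsection{Discussion and open problems}
The closest rigorous result that we know is in \cite{SS2}. There a single spiral at the
center of a large disk is glued to a boundary sink, and the limit of its spectrum is
determined. That construction needs less stability than we assume, but it uses rotational
symmetry, which makes the pattern an equilibrium in a rotating frame. Theorem \ref{t:main}
covers off-center spirals, other shapes and several spirals. To our knowledge part (iii)
is new even for the disk: a spectral gap gives a basin of attraction for each fixed $\eps$,
but no lower bound on its size.

Slow manifolds are classical for interacting fronts and pulses \cite{CP,FH,ZM}. In those
problems the state between the defects is exponentially stable. Here it is a wave train,
whose spectrum touches the imaginary axis and which carries phase perturbations across the
whole domain. In one space dimension, nonlinear stability of a single source is proved in
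\cite{BNSZ}, and stability of wave trains under bounded perturbations in \cite{dR}.

The results of \cite{MZ} concern smooth modulations on the whole space, without defects, for
times $O(1/\eps)$ in our units. We keep their reduction to frozen plane waves. Their Kreiss
symmetrizers give $L^2$ bounds, whereas (iii) requires $L^\infty$ bounds without loss. We
therefore use the Floquet transformation in Bloch form, with complex exponent, to show that
the local Green function is positive on a cone up to exponentially small errors.

Several other tools are borrowed. Complex shifts of the Floquet exponent are used for
pointwise bounds in \cite{OZ}, and invariant cones go back to Birkhoff \cite{Bi}. The
combination of a weighted and an unweighted norm follows \cite{Sa,PW}. Proposition
\ref{p:weighted} is proved by the method of limit operators \cite{RRS}. Appendix \ref{s:flat}
combines the phase modulation of \cite{DSSS,JZ,dR} with an iteration in the manner of
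\cite{AL}.

We obtain only an upper bound on the drift $Y$. Its leading term, which decides whether bound
states exist, remains to be found. We do not treat several spirals on the whole plane, where
the walls are unbounded and the sinks degenerate at infinity. Finally, we do not verify
Assumption \ref{a:spiral} for a specific system.

\section{Asymptotic solutions}\label{s:asym}

We first construct a function that increases along the rays from each core to the walls.
Let $G_*$ be the second smallest of the $G_i$, counted with multiplicity. Functions of $X$ are
evaluated at $X=\eps x$.

\begin{lemma}\label{l:rho}
For $\mathsf r$ small and $q\in\cQ_3$, the configuration $\eps q$ is admissible and each
$\Omega_j$ is star-shaped about $A_j$. There is a function
$\rho_q:\overline{\Omega^\eps}\to[-1/\eps,0]$, uniformly Lipschitz in $(q,x)$ and invariant under
$q\mapsto q+s\one$, such that
\begin{equation}\label{rho1}
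-\rho_q\asymp\dist(x,\Sigma^\eps)\asymp G_*/\eps
\end{equation}
and, for $x\in\Omega_j^\eps$ and $0\le s\le r_j$,
\begin{equation}\label{rho2}
\rho_q(x)+1/\eps\asymp r_j,\qquad\rho_q(x-se_j)\le\rho_q(x)-c_0s .
\end{equation}
\end{lemma}

\begin{proof}
Admissibility is an open condition, by compactness. It implies $|B_i-B_j|<|A_i-A_j|$, and so
$e_i\neq e_j$ wherever $d_i=d_j$, $i\ne j$. Along a ray $A_j+se$, consider the nonincreasing
functions $d_i-d_j$, $i\neq j$, and the signed distance to $\partial\Omega$. They are positive at
$s=0$. Let $\ell_j(e)$ be the first $s$ at which one of them vanishes. Those that vanish there
have derivative $e_i\cdot e_j-1<0$ or $e_0\cdot e_j<0$. Hence $\ell_j$ is locally a minimum of
finitely many smooth functions of $(Q,e)$. In particular it is Lipschitz, and
$G_*\asymp\ell_j(e)-s$ for $s\le\ell_j(e)$.

The ray does not meet $\Omega_j$ again after $\ell_j(e)$. Otherwise, by monotonicity of
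$d_i-d_j$, it would re-enter $\overline\Omega$ at a point of $\Omega_j\cap\partial\Omega$ with
$e_0\cdot e_j\ge0$. So $\Omega_j=\{A_j+se:0\le s\le\ell_j(e)\}$, and
$\rho_q=\min_jr_j/\ell_j(e_j)-1/\eps$ has the stated properties. For \eqref{rho1} we also use that
$G_*$ is Lipschitz and vanishes on $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:approx}]
(\emph{Phases.}) Choose a smooth map $\Theta$ from $\overline\Omega$, minus the centers of $\bar Q$, to
$\R/2\pi\mathbb Z$, with degree $m_j$ around the $j$th center. On a torus this is possible because
$\sum m_j=0$. On a neighborhood of $\Omega_j$, minus a small disk about the center,
$m_j\varphi_j-\Theta$ has degree zero. It therefore has a smooth real lift $\tilde\varphi_j(Q,X)$, which
on a torus we choose compatibly with lattice translations. Put
\[
\theta_j=r_j+\beta\log r_j+\Theta+\tilde\varphi_j+b_j,\qquad\theta_0=G_0/\eps .
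\]
A change of branch of $\Theta$ adds the same multiple of $2\pi$ to all $\theta_j$, so it does not
affect $S_I$. Inside the small disks we need only $p(\theta_j)$, with
$\theta_j=r_j+\beta\log r_j+m_j\varphi_j+b_j$ modulo $2\pi$. Outside them,
\begin{equation}\label{phases}
\theta_i-\theta_j=(d_i-d_j)/\eps+O(1)\quad(i\ne0),\qquad\nabla\theta_i-e_i=O(\eps),\qquad
V_j-p(\theta_j)=O(\eps).
\end{equation}
The last two bounds hold for all derivatives in $(x,q)$. For the last one this follows from
\eqref{far} and parabolic regularity, since $p(\theta_j-\omega t)$ solves \eqref{rd} up to an error that is
$O(1/r_j)$ with all derivatives.

(\emph{Gluing.}) Let $\chi$ be smooth, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. For a
small fixed $h_0>0$ put
\[
\chi_0=\chi\Big(\frac{G_0}{h_0}\Big),\qquad
\chi_i=\prod_j\chi\Big(\frac{d_i-d_j}{h_0}\Big)\ \ (i\neq0),\qquad
\chi_I=\prod_{i\in I}\chi_i\prod_{i\notin I}(1-\chi_i).
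\]
The $\chi_I$ form a smooth partition of unity. Call $I$ \emph{active} where $\chi_I\neq0$. There
$G_i\le h_0$ for $i\in I$, and $G_i\ge h_0/2$ for $i\notin I$. By compactness, $S_I((e_i);(\theta_i))$ is defined
wherever $I$ is active, if $h_0$ and $\mathsf r$ are small. Set
\[
\tilde U=\sum_I\chi_IS_I+\sum_j\pi_j\big(V_j-p(\theta_j)\big),\qquad
\pi_j=(1-\chi(\theta_0))\prod_{i\neq0,j}\Big(1-\chi\Big(\frac{d_i-d_j}\eps\Big)\Big),
\]
omitting the factors with index $0$ on a torus. The function $\pi_j$ is supported in $\Omega_j^\eps$ and
equals $1$ there when $G_*\ge\eps$. Thus $\tilde U=V_j$ on the part of $\Omega_j^\eps$ where $G_*\ge h_0$, which
contains $B(a_j,c/\eps)$. In particular $\tilde U$ is smooth.

(\emph{Residual.}) By interpolation, the exponential bound in Assumption \ref{a:sink}(i) holds for all
derivatives, at half the rate. Removing the indices $i\ne j$ one at a time, and using \eqref{rho1} and
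\eqref{phases}, we obtain \eqref{UV} for $\tilde U$ and all its derivatives. Hence the residual and its
$q$-derivative are $O(e^{-c\dist(x,\Sigma^\eps)})$.

They are also $O(\eps)$. Indeed, if $I$ and $I'$ are both active, then $S_I$ and $S_{I'}$ differ from
$S_{I\cap I'}$ by $O(e^{-c/\eps})$. By Assumption \ref{a:sink}(ii),
\[
D\sum_{i,l\in I}(e_i\cdot e_l)\,\partial_{\theta_i}\partial_{\theta_l}S_I+f(S_I)
+\omega\sum_{j\in I^+}\partial_{\theta_j}S_I=0
\]
identically in $(e,\theta)$. Where $G_*\le h_0$, all remaining terms are $O(\eps)$ with all derivatives, by
\eqref{phases} and because the $e_i$ vary on the scale $1/\eps$.

In the same way, the inward normal derivative $\mathsf n$ of $\tilde U$ on $\partial\Omega^\eps$ is $O(\eps)$ with all
derivatives. Extend it constantly along normals and put $U_q=\tilde U-\theta_0\chi(\theta_0)\mathsf n$. This
restores the boundary condition and preserves the preceding bounds. The geometric mean of the two
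residual bounds is \eqref{res}.
\end{proof}

\section{Linear estimates}\label{s:lin}

\subsection{Local Floquet transformation}
Let $P=p(e\cdot x-\omega t+\sigma)$ be a plane wave, in coordinates with $e=(1,0)$, and let
$P'=\partial_{x_1}P$. We study
\begin{equation}\label{planar}
\partial_tw=D\Delta w+(f'(P)+E(t,x))w\quad\text{on }\R^2,\qquad w(0)=g .
\end{equation}
A \emph{box} is a translate of $[-\pi,\pi)^2$. Let $\tilde p$ span $\ker L(0)^*$, with
$\int_0^{2\pi}\tilde p\cdot p'=1$, and put
\[
\langle g\rangle=\frac1{2\pi}\int\tilde p(x_1+\sigma)\cdot g(x)\,dx .
\]
Then $\langle1_ZP'(0)\rangle=1$ for every box $Z$. Note that $\lambda$ is analytic near $0$, real for real
arguments, and even in $\nu_2$. Thus $\nabla\lambda(0)=-c_ge$, and $\lambda''(0)$ is positive definite by
Assumption \ref{a:wave}(ii).

\begin{proposition}\label{p:floquet}
There is $\mu_0>0$ with the following property. Let $\tau\ge2$ and $|E|\le\tau^{-3}$, and let $g$ be
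supported in a box with center $y$. Let $x_0\in\R^2$, $z=x_0-y$, and $\mu\in\R^2$ with $|\mu|\le\mu_0$. Then on
$[\tau-1,\tau]\times B(x_0,20)$
\begin{equation}\label{expansion}
w=\tau^{-1}e^{\mu\cdot z+\tau\lambda(\mu)}
\Big(\Gamma\langle g\rangle P'+O(|\mu|+\tau^{-1/2})\|g\|_\infty\Big).
\end{equation}
Here $\Gamma=\Gamma(\tau,z,\mu)$ is real and bounded. If $z=-\tau\nabla\lambda(\mu)$ and $\tau$ is large, then
$\Gamma\ge c$.
\end{proposition}

\begin{proof}
We may take $y=0$ and absorb $\sigma$ into $p$. Suppose first that $E=0$. For $\nu=\mu+i\xi$, let $g_\nu$ be
the $2\pi$-periodic function equal to $\frac1{2\pi}\int e^{-\nu\cdot x}g\,dx_2$ for $|x_1|<\pi$. Then
$g=\int_\cB e^{\nu\cdot x}g_\nu(x_1)\,d\xi$, and so
\[
w(t,x)=\int_\cB e^{\nu\cdot x}\big(e^{tL(\nu)}g_\nu\big)(x_1-\omega t)\,d\xi .
\]
Choose $\xi_0$, and then $\mu_0$, small. For $|\mu|\le2\mu_0$ and $t\ge1$ we have, as operators from $L^2$ to
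$L^\infty$,
\[
e^{tL(\nu)}=1_{|\xi|\le\xi_0}\,e^{t\lambda(\nu)}\Pi(\nu)+O\big(e^{t\lambda(\mu)-ct(1+|\xi|^2)}\big),
\]
where $\Pi(\nu)$ is the eigenprojection. For bounded $\xi$ this follows from Assumption \ref{a:wave} by
perturbation theory for sectorial operators. For large $\xi_2$ it follows from the $L^2$ and $H^1$
energy estimates.

For $|\xi|\le\xi_0$ we have $\operatorname{Re}\lambda(\nu)\le\lambda(\mu)-c|\xi|^2$ and
$\Pi(\nu)g_\nu=\langle g\rangle p'+O(|\nu|)\|g\|_\infty$. On the cylinder under consideration,
$e^{\nu\cdot x+t\lambda(\nu)}=e^{\nu\cdot z+\tau\lambda(\nu)}(1+O(|\nu|))$. This gives \eqref{expansion} for
$|\mu|\le2\mu_0$, with
\[
\Gamma=\tau\int_{|\xi|\le\xi_0}e^{i\xi\cdot z+\tau(\lambda(\mu+i\xi)-\lambda(\mu))}\,d\xi .
\]
This is bounded, and it is real by the symmetry $\xi\mapsto-\xi$. If $z=-\tau\nabla\lambda(\mu)$, the linear term in
the exponent vanishes. Then $\Gamma\to2\pi(\det\lambda''(\mu))^{-1/2}$ as $\tau\to\infty$, uniformly in $\mu$.

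Now let $|\mu|\le\mu_0$ and $\zeta=z+\tau\nabla\lambda(\mu)$. Put $\mu'=-c_1\zeta/(\tau+|\zeta|)$, with $c_1\le\mu_0$ small.
By Taylor's formula,
\begin{equation}\label{tilt}
(\mu+\mu')\cdot z+\tau\lambda(\mu+\mu')\le\mu\cdot z+\tau\lambda(\mu)-\frac{c_1}2\frac{|\zeta|^2}{\tau+|\zeta|}.
\end{equation}
Apply \eqref{expansion} with $\mu+\mu'$ and sum over a tiling by boxes. For $E=0$ and data of arbitrary
support we get
\[
\|e^{-\mu\cdot x}w(t)\|_\infty\le Ce^{t\lambda(\mu)}\|e^{-\mu\cdot x}g\|_\infty ,
\]
the case $t\le2$ being trivial. By Duhamel's formula and Gronwall's inequality, a term $|E|\le\tau^{-3}$
changes $e^{-\mu\cdot x-t\lambda(\mu)}w$ by $O(\tau^{-2})\|g\|_\infty$ for $t\le\tau$. This is absorbed by the error in
\eqref{expansion}.
\end{proof}

\begin{corollary}\label{c:gauss}
In the same setting let $\zeta=z-c_g\tau e$ and $\cG(\tau,\zeta)=\tau^{-1}e^{-c|\zeta|^2/(\tau+|\zeta|)}$. With suprema
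over $[\tau-1,\tau]\times B(x_0,20)$,
\begin{equation}\label{gauss}
\sup|w|\le C\cG\|g\|_\infty,\qquad\inf_{b\in\R}\sup|w-bP'|\le C\tau^{-1/2}\cG\|g\|_\infty .
\end{equation}
Next let $E=0$, and let $\varrho$ be Lipschitz with $\varrho(x-se)\le\varrho(x)-c_0s$ for $s\ge0$. If $\eta>0$ is small,
depending on $c_0$ and $\operatorname{Lip}\varrho$, then for data of arbitrary support
\begin{equation}\label{sweep}
|g|\le e^{\eta\varrho}\quad\Longrightarrow\quad|w(\tau)|\le Ce^{-c\eta\tau}e^{\eta\varrho}.
\end{equation}
\end{corollary}

\begin{proof}
For \eqref{gauss}, use \eqref{tilt} with $\mu=0$ and apply \eqref{expansion} with $\mu'$. The factor
$\tau^{1/2}|\mu'|$ is absorbed by the exponential. For \eqref{sweep}, note that
$\varrho(y)\le\varrho(x_0)-c_0c_g\tau+C|\zeta|$, and that the sum of $\cG e^{C\eta|\zeta|}$ over a tiling is at most
$Ce^{C\eta^2\tau}$.
\end{proof}

\subsection{Weighted estimates}
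For $\eta>0$ put
\[
\|v\|_q=\sup e^{-\eta\rho_q}|v|,\qquad\varkappa=e^{-\eta/\eps}.
\]
By Lemma \ref{l:rho} and \eqref{res}, if $\eta$ is small then
\begin{equation}\label{norms}
\|v\|_\infty\le\|v\|_q\le\varkappa^{-1}\|v\|_\infty,\quad
\|v\|_{q'}\le e^{C|q-q'|}\|v\|_q,\quad
\|\cR_q\|_q+\|\partial_q\cR_q\|_q\le C\eps^{1/2}.
\end{equation}
By \eqref{far}, the three derivatives of $V_j$ with respect to $(a_j,b_j)$ are linearly independent on
$B(a_j,r_0)$, for some fixed $r_0$. Let $\Lambda_qv\in\R^{3N}$ list, for $j=1,\dots,N$, the coordinates of the
$L^2(B(a_j,r_0))$ projection of $v$ on their span. Since $U_q=V_j$ and $\rho_q=-1/\eps+O(1)$ near these disks,
we have for $|q-q'|\le1$
\begin{equation}\label{Lambda}
\Lambda_q\partial_qU_q=\mathrm{Id},\qquad|\Lambda_qv|\le C\varkappa\|v\|_q,\qquad
|\Lambda_qv-\Lambda_{q'}v|\le C\varkappa|q-q'|\,\|v\|_q .
\end{equation}
Hence $\partial_qU_q\Lambda_q$ is uniformly bounded, and Lipschitz in $q$, for the weighted norm. Subtracting it
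removes the $3N$ neutral modes.

\begin{proposition}\label{p:weighted}
For every sufficiently small $\eta>0$ there are $\delta_1,\gamma,C>0$ with the following property. Let
$q(t)\in\cQ_3$ be Lipschitz with $|\dot q+\omega\one|\le\delta_1$, and let $|E|\le\delta_1$. Then solutions of
\begin{equation}\label{feedback}
\partial_tz=D\Delta z+(f'(U_q)+E)z-\partial_qU_q\Lambda_qz+F
\end{equation}
on $\Omega^\eps$, with the boundary conditions, satisfy for $t\ge s$
\[
\|z(t)\|_{q(t)}\le Ce^{-\gamma(t-s)}\|z(s)\|_{q(s)}+C\int_s^te^{-\gamma(t-t')}\|F(t')\|_{q(t')}\,dt'.
\]
\end{proposition}

\begin{proof}
First let $E=0$, $F=0$ and $\dot q=-\omega\one$. The equation is then $T_*$-periodic and the norm does not depend
on $t$. The period map $\Phi$ is compact and uniformly bounded. We claim that
\begin{equation}\label{lower}
\|(\varsigma-\Phi)z\|_q\ge c\|z\|_q\qquad\text{for }|\varsigma|\ge1 .
\end{equation}
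If not, there are $\eps_n\to0$, $q_n$, $\varsigma_n\to\varsigma$ with $|\varsigma|\ge1$, and solutions $z_n$ with
$\|z_n(0)\|_{q_n}=1$ and $\|z_n(T_*)-\varsigma_nz_n(0)\|_{q_n}\to0$. Write $\rho_n=\rho_{q_n}$, and let $x_n$ maximize
$e^{-\eta\rho_n}|z_n(T_*)|$. Along a subsequence, $e^{-\eta\rho_n(x_n)}z_n(T_*+t,x_n+x)$ converges locally uniformly
for $t\ge0$ to a function $z$. It satisfies
\[
z(0,0)\ne0,\qquad z(t+T_*)=\varsigma z(t),\qquad|z(0)|\le Ce^{\eta\varrho},
\]
where $\varrho=\lim(\rho_n(x_n+\cdot)-\rho_n(x_n))$. We may assume that $x_n$ lies in the $j$th cell. After the
normalization the nonlocal term is $O(\varkappa e^{-\eta\rho_n(x_n)})$. By \eqref{rho2} it disappears in the limit if
$r_j(x_n)\to\infty$. After a further extraction there are three cases.

(\emph{Bulk: $r_j(x_n)\to\infty$ and $\rho_n(x_n)\to-\infty$.}) By \eqref{UV} and \eqref{far}, $z$ solves the linearization
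about a plane wave with direction $e=\lim e_j(\eps_nx_n)$. By \eqref{rho2}, estimate \eqref{sweep} applies. Hence
$z(t,0)\to0$, which contradicts $|\varsigma|\ge1$.

(\emph{Walls: $\rho_n(x_n)$ bounded.}) Let $I$ be the set of indices for which $G_i(\eps_nx_n)/\eps_n$ stays bounded. We
may assume that the other quotients tend to infinity. Then $|I|\ge2$, and every active set contains $I$. By
\eqref{phases}, the $\theta_i$, $i\in I$, converge to functions of the form \eqref{affine}, after a common multiple of
$2\pi$ is subtracted from those with $i\neq0$. So $z$ solves the linearization about $S_I$, with Neumann conditions
if $0\in I$. By \eqref{rho1}, $\varrho\le C-cg_*$. This contradicts Assumption \ref{a:sink}(iii).

(\emph{Core: $r_j(x_n)$ bounded.}) Now $z=O(e^{C\eta|x|})$, where $C\eta\le\eta_0$, and
\[
\partial_tz=D\Delta z+f'(V)z-\cE\Lambda z
\]
for a single spiral $V$. The three columns of $\cE(t)$ are its periodic symmetry modes, and $\Lambda\cE=\mathrm{Id}$. The
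function $w=z+\cE\int_0^t\Lambda z$ solves the linearization about $V$, and $w(T_*)-\varsigma w(0)$ lies in the range of
$\cE(0)$. If $\varsigma=1$, then $w(0)\in\ker(\Phi_*-1)^2$. If $\varsigma\ne1$, then adding an element of that range to $w(0)$
gives an element of $\ker(\Phi_*-\varsigma)$. In both cases Assumption \ref{a:spiral} shows that $w(0)$ lies in the range
of $\cE(0)$. Hence $z=\cE(t)y(t)$ with $y(t)\in\mathbb C^3$, and the equation gives $\dot y=-y$. This again contradicts
$|\varsigma|\ge1$.

This proves \eqref{lower}. Since $\Phi$ is compact, its resolvent is uniformly bounded for $|\varsigma|\ge1$, and hence for
$|\varsigma|\ge1-c$. Cauchy's formula gives $\|\Phi^l\|\le C(1-c)^l$. Fix $l$ such that the right side is at most $1/4$.

In the general case, on any interval of length $lT_*$ the path $q$ is $O(\delta_1)$-close to a free rotation. By
\eqref{norms}, \eqref{Lambda} and Gronwall's inequality, the evolution operator over such an interval has norm at most
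$1/2$ if $\delta_1$ is small. Iteration and Duhamel's formula finish the proof.
\end{proof}

\subsection{An approximate maximum principle}
Proposition \ref{p:weighted} allows amplification by $1/\varkappa$ in $L^\infty$. To exclude this we apply Proposition
\ref{p:floquet} to \eqref{lin}. This requires $u$ to be much closer to a plane wave, locally, than we have assumed. The
next lemma, proved in Appendix \ref{s:flat}, shows that this is automatic. Let $\cC_l=[-l,0]\times B(0,l)$ and
\[
u^\circ=-\omega^{-1}\partial_tu .
\]
Note that $u^\circ$ is an exact solution of \eqref{lin}, bounded for $t\ge1$, and that $P^\circ=P'$.

\begin{lemma}\label{l:flat}
There is $\delta_\flat>0$ with the following property. Let $R$ be large, and let $u$ be a solution on $\cC_R$ that is
within $\delta_\flat$ of a plane wave. Then there is a plane wave $P$ with the same direction such that
\[
|u-P|+|u^\circ-P'|\le C\,l\,R^{-1/2}\quad\text{on }\cC_l,\qquad1\le l\le R/4 .
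\]
\end{lemma}

For the rest of this section $u$, $w$ and $q$ are as in Theorem \ref{t:lin}, with $w$ real and $\delta_*\le\delta_\flat/2$. We
write $\rho=\rho_q$. For $x\in\Omega_j^\eps$ put
\[
\mathsf s(t,x)=\min\{t,\,r_j(x),\,-\rho(x)\},\qquad
\cN(t,x)=\min_{b\in\R}\Big(|b|+K\|w(t)-bu^\circ(t)\|_{L^\infty(B(x,5))}\Big).
\]
Here $K\ge1$ is fixed so that $|\langle g\rangle|\le\frac K4\|g\|_\infty$ for $g$ supported in a box. For $t\ge1$,
\begin{equation}\label{equiv}
c\|w(t)\|_{L^\infty(B(x,5))}\le\cN(t,x)\le K\|w(t)\|_{L^\infty(B(x,5))}.
\end{equation}
The quantity $\cN$ plays the part of the symmetrized energy: it is equivalent to the local size of $w$, and the
leading constant in the following estimate is exactly one.

\begin{lemma}\label{l:step}
For every sufficiently small $\kappa>0$ there are $\mu_1,R_0,c,C>0$, independent of $\eta$, with the following
property. Let $x\in\Omega_j^\eps$, $\mathsf s(t,x)\ge R_0$ and $\tau=\mathsf s(t,x)^{1/36}$. Then there is a point $y$ with
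$|y-x+c_g\tau e_j|\le\kappa\tau$ such that
\[
\cN(t,x)\le\cN(t-\tau,y)+Ce^{-c\tau}\cW(x),\qquad\cW(x):=\sup_{t',x'}e^{-\mu_1|x'-x|}|w(t',x')| .
\]
\end{lemma}

\begin{proof}
(\emph{Freezing.}) Write $\mathsf s=\mathsf s(t,x)$ and $e=e_j(\eps x)$. By \eqref{UV} and \eqref{far}, on the cylinder
$(t,x)+\cC_{\mathsf s^{1/3}}$ the solution $u$ is within $\delta_*+C\mathsf s^{-1/3}\le\delta_\flat$ of a plane wave with direction
$e$. Lemma \ref{l:flat} gives a plane wave $P$ with
\begin{equation}\label{frozen}
|u-P|+|u^\circ-P'|\le C\tau^2\mathsf s^{-1/6}=C\tau^{-4}\quad\text{on }(t,x)+\cC_{2\tau^2}.
\end{equation}
Let $E=f'(u)-f'(P)$ on this cylinder and $E=0$ elsewhere. Proposition \ref{p:floquet} then applies, with initial
time $t-\tau$.

Tile the plane by boxes $Z$ with centers $y_Z$, and put $\zeta_Z=x-y_Z-c_g\tau e$. Call $Z$ \emph{central} if
$|\zeta_Z|\le\kappa\tau$. Let $\cN_*$ be the largest value of $\cN(t-\tau,y_Z)$ over central boxes, and let $y$ be a center
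where it is attained. Consider the two solutions
\[
w_\pm=\cN_*u^\circ\mp w
\]
of \eqref{lin}. By \eqref{equiv}, $|w_\pm(t',x')|\le Ce^{\mu_1(|x'-x|+2c_g\tau)}\cW(x)$ for $t'\ge1$.

(\emph{Tails.}) Cut off $w_\pm$ between the distances $\tau^2$ and $\tau^2+1$ from $x$. The result solves \eqref{planar}
with a commutator as source. This source contributes $O(e^{C\tau-(1-\mu_1)\tau^2})\cW(x)$ on $B(x,5)$ at time $t$. By
\eqref{gauss}, the data in the noncentral boxes contribute at most
\[
C\sum_{|\zeta_Z|>\kappa\tau}\cG(\tau,\zeta_Z)\,e^{\mu_1(|\zeta_Z|+3c_g\tau)}\cW(x).
\]
If $\mu_1\ll\kappa^2$, both contributions are $O(\mathsf e)$, where $\mathsf e:=e^{-c\tau}\cW(x)$.

(\emph{Positivity.}) For a central box, the inverse function theorem gives $\mu$ with $x-y_Z=-\tau\nabla\lambda(\mu)$ and
$|\mu|\le C\kappa$. Let $R_0$ be large. By \eqref{expansion} and \eqref{frozen}, data $g$ supported in $Z$ produce on $B(x,5)$,
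at time $t$, the function
\begin{equation}\label{positive}
\gamma_Z\big(\langle g\rangle u^\circ(t)+O(\kappa)\|g\|_\infty\big),\qquad\gamma_Z>0 .
\end{equation}
Here and below, the constants multiplying $\kappa$ do not depend on $\kappa$.

Since $Z\subset B(y_Z,5)$, we can write $w(t-\tau)=b_Zu^\circ+k_Z$ on $Z$, with $|b_Z|+K\|k_Z\|_\infty\le\cN_*$. Thus
$g=1_Zw_\pm(t-\tau)$ equals $hu^\circ\mp k_Z$ on $Z$, where $h=\cN_*\mp b_Z\ge K\|k_Z\|_\infty$. By \eqref{frozen} and the choice
of $K$, we have $\langle g\rangle\ge h/2$ and $\|g\|_\infty\le Ch\le C\langle g\rangle$. Summing \eqref{positive} over the central boxes
gives numbers $b_\pm\ge0$ with
\begin{equation}\label{cone}
w_\pm(t)=b_\pm\big(u^\circ(t)+O(\kappa)\big)+O(\mathsf e)\quad\text{on }B(x,5).
\end{equation}

(\emph{Conclusion.}) Replacing $w$ by $-w$ if necessary, assume $b_+\le b_-$. Add the two relations \eqref{cone}. Since
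$\|u^\circ(t)\|_{L^\infty(B(x,5))}\ge c$, we get $b_+\le(1+C\kappa)\cN_*+O(\mathsf e)$. The relation for $w_+$ reads
$w(t)=(\cN_*-b_+)u^\circ(t)+O(\kappa)b_++O(\mathsf e)$. Hence
\[
\cN(t,x)\le|\cN_*-b_+|+CK\kappa b_++O(\mathsf e).
\]
If $b_+\le\cN_*$, this is at most $\cN_*+O(\mathsf e)$, provided $CK\kappa\le1$. If $b_+>\cN_*$, it is at most
$CK\kappa\cN_*+O(\mathsf e)$, which gives the same bound for small $\kappa$.
\end{proof}

We now fix $\kappa\le c_g/2$ as in Lemma \ref{l:step}, with $\kappa\operatorname{Lip}\rho\le c_0c_g/2$. We then fix $\eta$ as in
Proposition \ref{p:weighted}, with $\eta\operatorname{Lip}\rho\le\mu_1$.

\begin{proof}[Proof of Theorem \ref{t:lin}]
Let $R\ge R_0$ be large. Until the last step, constants do not depend on $R$. Put
\[
H=1+e^{\eta(\rho+R)},\qquad\cM=\sup_{[0,t_1]\times\Omega^\eps}|w|/H .
\]
Let $\cD$ be the supremum of $|w|$ over the set where $t\le R$ or some $r_j\le R+5$. By the choice of $\eta$, we have
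$\cW(x)\le\cM H(x)\le2\cM$ whenever $\rho(x)\le-R$.

(\emph{Away from the walls.}) Start from a point $(t,x)$ with $x\in\Omega_j^\eps$ and $\mathsf s(t,x)\ge R$. Apply Lemma
\ref{l:step} repeatedly, as long as $\mathsf s\ge R$. The points stay in $\Omega_j^\eps$, because $\tau\ll\mathsf s$. In each step $t$,
$r_j$ and $\rho$ decrease by at least $\tau$, $c_g\tau/2$ and $c_0c_g\tau/2$ respectively, and so each by at least $1$. The
process therefore stops at a point with $t<R$ or $r_j<R$, where $\cN\le K\cD$. Each of the three sequences $t$, $r_j$,
$-\rho$ visits an interval $[R+l,R+l+1)$ at most once. Hence the sum of the numbers $e^{-c\tau}$ is at most
\[
\vartheta(R):=3\sum_{l\ge0}\exp\big(-c(R+l)^{1/36}\big),
\]
which tends to $0$ as $R\to\infty$. With \eqref{equiv}, this proves
\begin{equation}\label{bulk}
|w|\le C\cD+C\vartheta(R)\cM\quad\text{where }\rho\le-R .
\end{equation}

(\emph{Near the walls.}) Fix $C_0$ large compared with $\operatorname{Lip}\rho$. Let $\chi_R$ be a smooth cutoff with bounded
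derivatives, equal to $1$ where $\rho\ge-R-C_0$ and to $0$ where $\rho\le-R-2C_0$. Then $z=\chi_Rw$ satisfies the boundary
conditions and vanishes near the cores, so $\Lambda z=0$. Hence $z$ solves \eqref{feedback} along the path
$q-\omega t\one$, with $|E|\le C\delta_*\le\delta_1$ and $F=-[D\Delta,\chi_R]w$. Interior gradient estimates and \eqref{bulk} give, for
$t\ge1$,
\[
\|z(1)\|_q+\|F(t)\|_q\le Ce^{\eta R}\big(\cD+\vartheta(R)\cM\big).
\]
By Proposition \ref{p:weighted}, $|w|\le CH(\cD+\vartheta(R)\cM)$ where $\rho\ge-R$.

Together with \eqref{bulk}, this gives $\cM\le C\cD+C\vartheta(R)\cM$. Fix $R$ with $C\vartheta(R)\le1/2$. Then $\sup|w|\le C\cD$.
Since $\|w(t)\|_\infty\le C\|w(0)\|_\infty$ for $t\le R$, the theorem follows with $R_*=R+5$.
\end{proof}

\section{Nonlinear convergence}\label{s:nonlin}

Let $0\le\psi(q)\le1$ be a smooth function with bounded gradient, constant in the direction $\one$, equal to $1$ on
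$\cQ_2$, and supported in the interior of $\cQ_3$. Consider the system
\begin{align}
\dot q&=-\omega\one+\psi(q)\Lambda_qv,\label{qeq}\\
\partial_tv&=D\Delta v+f(U_q+v)-f(U_q)-\partial_qU_q\Lambda_qv+\cR_q .\label{veq}
\end{align}
It is locally well posed in $\cQ_3\times C(\overline{\Omega^\eps})$, and solutions continue while $v$ is bounded. As long as
$q\in\cQ_2$, the function $u=U_q+v$ solves \eqref{rd}.

Call $v$ \emph{small} if $\|v\|_\infty\le\delta_2$, where $\delta_2>0$ is a fixed, sufficiently small constant. Call a path
$q(t)\in\cQ_3$ \emph{slow} if $|\dot q+\omega\one|\le\delta_1$. If $v$ is small, then solutions of \eqref{qeq} are slow. A small
solution of \eqref{veq} along a slow path solves \eqref{feedback} with $E=O(\delta_2)$ and $F=\cR_q$. Therefore
\begin{equation}\label{vbound}
\|v(t)\|_q\le Ce^{-\gamma(t-s)}\|v(s)\|_q+C\eps^{1/2}.
\end{equation}
Here and below, each norm uses the value of $q$ at the same time.

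Next let $v$ and $v'$ be small solutions of \eqref{veq} along slow paths $q$ and $q'$, with $|q-q'|\le1$ on $[s,t]$. By
\eqref{norms} and \eqref{Lambda}, $v-v'$ solves \eqref{feedback} along $q$, with $E=O(\delta_2)$ and
$\|F\|_q\le C(1+\|v'\|_{q'})|q-q'|$. Therefore
\begin{equation}\label{vdiff}
\|(v-v')(t)\|_q\le Ce^{-\gamma(t-s)}\|(v-v')(s)\|_q+C\int_s^te^{-\gamma(t-t')}(1+\|v'\|_{q'})|q-q'|\,dt',
\end{equation}
while
\begin{equation}\label{qdiff}
|\psi(q)\Lambda_qv-\psi(q')\Lambda_{q'}v'|\le C\varkappa\big(\|v-v'\|_q+\|v'\|_{q'}|q-q'|\big).
\end{equation}

\subsection{Prepared data: the slow manifold}

\begin{proof}[Proof of Theorem \ref{t:main}(i) and (ii)]
We use the Lyapunov--Perron method. Let $q(\cdot)$ be a slow path on $(-\infty,0]$. Since $\|v\|_\infty\le\|v\|_q$, the
nonlinear part of \eqref{veq} is quadratic in the weighted norm. Proposition \ref{p:weighted} and the contraction
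principle give a solution $v[q]$ of \eqref{veq} on $(-\infty,0]$ with $\|v[q]\|_q\le C\eps^{1/2}$. By \eqref{vdiff} it is the
only small one.

For two slow paths put $\mathsf d(q,q')=\sup_{t\le0}e^{\gamma t/2}|q(t)-q'(t)|$. This is a complete metric. We claim that
\begin{equation}\label{LP}
\|(v[q]-v[q'])(t)\|_q\le Ce^{-\gamma t/2}\mathsf d(q,q')\quad\text{if }|q(t)-q'(t)|\le1 .
\end{equation}
To see this, apply \eqref{vdiff} from the last time $s\le t$ at which $|q-q'|=1$, or let $s\to-\infty$ if there is none. At
such a time $\|(v[q]-v[q'])(s)\|_q\le C\le Ce^{-\gamma s/2}\mathsf d(q,q')$, and \eqref{LP} follows. Consequently, for all $t\le0$,
\[
|\Lambda_qv[q]-\Lambda_{q'}v[q']|(t)\le C\varkappa e^{-\gamma t/2}\mathsf d(q,q').
\]
When $|q(t)-q'(t)|\ge1$ this holds because each term is $O(\varkappa)$.

Given $q_0\in\cQ_3$, map the path $q$ to the solution $\tilde q$ of
\[
\dot{\tilde q}=-\omega\one+\psi(\tilde q)\Lambda_qv[q],\qquad\tilde q(0)=q_0 .
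\]
This is again a slow path in $\cQ_3$. For two sets of data we have
\[
\mathsf d(\tilde q,\tilde q')\le|q_0-q_0'|+C\varkappa\big(\mathsf d(q,q')+\mathsf d(\tilde q,\tilde q')\big).
\]
So the map has a unique fixed point $q$, which is $2$-Lipschitz in $q_0$. Put $h(q_0)=v[q](0)$. By \eqref{LP},
\begin{equation}\label{h}
\|h(q_0)\|_{q_0}\le C\eps^{1/2},\qquad\|h(q_0)-h(q_0')\|_{q_0}\le C|q_0-q_0'|\quad\text{for }|q_0-q_0'|\le1 .
\end{equation}
By uniqueness, $h$ is periodic, and its graph consists exactly of the points through which \eqref{qeq}--\eqref{veq} has a
small backward solution defined for all negative times. By \eqref{vbound} and continuity, these solutions remain small for
all positive times too. Hence the graph is invariant.

Set $\cU_q=U_q+h(q)$ and $Y(q)=\Lambda_qh(q)$. Then (ii) and the estimate in (i) follow from \eqref{h}, \eqref{Lambda} and
\eqref{rho1}. The map $\cU$ is locally bi-Lipschitz because
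$\Lambda_q(\cU_{q'}-\cU_q)=q'-q+O(|q'-q|^2+\varkappa|q'-q|)$.
\end{proof}

\subsection{Prescribed data: uniform attraction}

\begin{lemma}\label{l:attract}
There is $\gamma'>0$ with the following property. If $(q,v)$ solves \eqref{qeq}--\eqref{veq} and $v$ is small on $[0,t_1]$,
then $d(t)=\|v-h(q)\|_q$ satisfies $d(t)\le Ce^{-\gamma't}d(0)$ on $[0,t_1]$.
\end{lemma}

\begin{proof}
Fix $T_1$ such that $Ce^{-\gamma T_1}\le1/4$ in \eqref{vdiff}. Let $(q',v')$ be the solution on the graph of $h$ with
$q'(s)=q(s)$. If $\delta_2$ is small, then $|q-q'|\le1$ on $[s,s+T_1]$. Also $\|v'\|_{q'}\le1$. By \eqref{vdiff}, \eqref{qdiff} and
Gronwall's inequality, on this interval
\[
|q-q'|\le C\varkappa d(s),\qquad\|v-v'\|_q\le Ce^{-\gamma(t-s)}d(s)+C'\varkappa d(s).
\]
With \eqref{h}, this gives $d\le Cd(s)$ on the interval and $d(s+T_1)\le d(s)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(iii)]
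For $s\in[0,1]$ let $(q^s,v^s)$ solve \eqref{qeq}--\eqref{veq} with
\[
q^s(0)=q_0,\qquad v^s(0)=h(q_0)+s(u_0-\cU_{q_0}),
\]
and put $u^s=U_{q^s}+v^s$. Then $u^0$ lies on the slow manifold and $u^1(0)=u_0$. While $v^s$ is small, Lemma
\ref{l:attract} and \eqref{Lambda} give
\begin{equation}\label{decay}
\|v^s-h(q^s)\|_{q^s}\le C\delta\varkappa^{-1}e^{-\gamma't},\qquad
|\dot q^s+\omega\one-\psi(q^s)Y(q^s)|\le C\delta e^{-\gamma't}.
\end{equation}
The first bound is at most $C\delta$ for $t\ge t_\eps:=\eta/(\gamma'\eps)$. It remains to control the interval $[0,t_\eps]$.

Let $t_1\le t_\eps$ be maximal such that all $v^s$ are small on $[0,t_1]$. On this interval \eqref{decay} gives
\[
|q^s(t)-q_0+\omega t\one|\le C\delta+C\varkappa t_\eps .
\]
Thus $q^s\in\cQ_2$, and each $u^s$ solves \eqref{rd}. If $\delta_2$, $\delta_0$ and $\eps$ are small, each $u^s$ satisfies the
hypothesis of Theorem \ref{t:lin} with $q=q_0$.

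We first estimate $w=\partial_su^s$, which solves \eqref{lin} for $u=u^s$, near the cores. For $s,s'\in[0,1]$ put
\[
\mathsf y=|q^s-q^{s'}|,\qquad\mathsf z=\varkappa\|v^s-v^{s'}\|_{q^s},\qquad\mathsf a(t)=\delta e^{-\gamma't}+\varkappa .
\]
By \eqref{vdiff}, \eqref{qdiff} and \eqref{decay},
\[
\mathsf z(t)\le C\delta|s-s'|e^{-\gamma t}+C\int_0^te^{-\gamma(t-t')}\mathsf a\mathsf y\,dt',\qquad
\mathsf y(t)\le C\int_0^t(\mathsf z+\mathsf a\mathsf y)\,dt'.
\]
Hence $\mathsf y(t)\le C\delta|s-s'|+C\int_0^t\mathsf a\mathsf y$. Since $\int_0^{t_\eps}\mathsf a\le C$, Gronwall's inequality gives
$\mathsf y+\mathsf z\le C\delta|s-s'|$. Within distance $R_*$ of the centers of $q_0$ we have $|u^s-u^{s'}|\le C(\mathsf y+\mathsf z)$, by
\eqref{rho2}. So $|w|\le C\delta$ there.

Since also $\|w(0)\|_\infty=\delta$, Theorem \ref{t:lin} gives $|w|\le C\delta$ on all of $[0,t_1]\times\Omega^\eps$. Integrating in $s$,
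we find
\begin{equation}\label{close}
\|u^s-\cU_{q^s}\|_\infty\le\|u^s-u^0\|_\infty+C|q^s-q^0|\le C\delta .
\end{equation}
Therefore $\|v^s\|_\infty\le C\delta_0+C\eps^{1/2}\le\delta_2/2$, for $\delta_0$ small. By continuity, $t_1=t_\eps$. For $t\ge t_\eps$,
\eqref{decay} gives the same strict bound, so $v^1$ is small for all time.

Take $q=q^1$. The estimates in (iii) are \eqref{decay} and \eqref{close}. Finally
$|\dot q+\omega\one|\le C\mathsf a(t)$, and $q$ must move a distance $\mathsf r/\eps$ transversally to $\one$ in order to leave $\cQ_2$.
This takes time at least $1/\varkappa=e^{\eta/\eps}$.
\end{proof}

\appendix

\section{Improvement of flatness}\label{s:flat}

Here we prove Lemma \ref{l:flat}. Let $|u-P|\le\delta_\flat$ on $\cC_R$, where $P$ has direction $e=(1,0)$. Put
$P_\sigma(t,x)=P(t,x+\sigma e)$ and $\mathcal L=\partial_t-D\Delta-f'(P)$. Constants do not depend on $\delta_\flat$. Fix $\sigma_0>0$
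such that $\|p(\cdot+\sigma)-p(\cdot+\sigma')\|_\infty\ge c|\sigma-\sigma'|$ for $|\sigma|,|\sigma'|\le\sigma_0$. For $l\le R-10$ define
\[
M(l)=\sup_{(t,x)\in\cC_l}\ \min_{|\sigma|\le\sigma_0}\ \sup_{[t-1,t]\times B(x,10)}|u-P_\sigma|\ \le\ \delta_\flat .
\]
We claim that there are $A,C_1\ge1$ such that
\begin{equation}\label{improve}
M(l-AS)\le C_1\big(\delta_\flat S^{-1/2}+M(l)^2S^{1/2}\big)\qquad\text{for }2\le S<l/A .
\end{equation}

(\emph{Modulation.}) Write $M=M(l)$. The optimal shifts $\sigma$ are $O(\delta_\flat)$, and those of neighboring cylinders differ by
$O(M)$. By parabolic regularity, the derivatives of $u-P_\sigma$ are $O(M)$ on slightly smaller cylinders. Patch the shifts by
a partition of unity at unit scale. This gives a smooth function $\phi$ on $\cC_{l-C}$ such that $\phi=O(\delta_\flat)$, the first and
second derivatives of $\phi$ are $O(M)$, and
\[
(\partial^\alpha u)(t,x-\phi e)=\partial^\alpha P(t,x)+O(M),\qquad|\alpha|\le2 .
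\]
Put $\tilde u(t,x)=u(t,x-\phi e)$ and $v=\tilde u-P=O(M)$. By the chain rule and $\mathcal LP'=0$,
\[
\partial_t\tilde u-D\Delta\tilde u-f(\tilde u)
=-\phi_tP'+2D\nabla\phi\cdot\nabla P'+(\Delta\phi)DP'+O(M^2)=-\mathcal L(\phi P')+O(M^2).
\]
The left side equals $\mathcal Lv+O(M^2)$. Hence $W=v+\phi P'$ satisfies
\[
\mathcal LW=O(M^2),\qquad|W|+|\nabla W|\le C\delta_\flat .
\]

(\emph{Linear smoothing.}) Let $(t_0,x_0)\in\cC_{l-AS}$, with $A$ large. Cut off $W$ at distance $(c_g+1)S+30$ from $x_0$, and
apply Duhamel's formula from time $t_0-S$. For time lags at least $2$ use \eqref{gauss}, summed over boxes. For smaller lags
use the ordinary Gaussian bounds. The commutator with the cutoff is $O(\delta_\flat)$ and is supported where $|\zeta|\ge S$. We obtain
a constant $b$ such that, on $[t_0-1,t_0]\times B(x_0,20)$,
\[
\mathsf m:=\sup|W-bP'|\le C\delta_\flat S^{-1/2}+CM^2\int_0^S(1+\tau)^{-1/2}\,d\tau+C\delta_\flat e^{-cS}.
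\]
Choosing $b$ optimally, we also have $\mathsf m+|b|\le C\delta_\flat$.

On this cylinder $v=(b-\phi)P'+O(\mathsf m)$, and $\phi$ varies by $O(M)$. Hence $b-\phi=O(M+\mathsf m)$, and Taylor's formula gives
\[
u(t,x-\phi e)=P(t,x+(b-\phi)e)+O(\mathsf m+M^2)=P_b(t,x-\phi e)+O(\mathsf m+M^2).
\]
The points $x-\phi e$ cover $B(x_0,10)$. This proves \eqref{improve}.

(\emph{Iteration.}) Take $\delta_\flat\le(4C_1)^{-2}$. Put $S_i=(4C_1)^24^i$, $l_0=R-10$ and $l_{i+1}=l_i-AS_i$. By \eqref{improve} and
induction, $M(l_i)\le2^{-i}\delta_\flat$. The last $i$ with $l_i\ge R/2$ has $4^i\ge cR$. Thus $M(R/2)\le CR^{-1/2}$. In $\cC_{l+1}$
the optimal shifts differ from the one at the origin by at most $ClM(R/2)$. Together with parabolic regularity, this proves
the lemma. \qed

\section{Sinks for the Ginzburg--Landau equation}\label{s:gl}

Equation \eqref{gl} has the plane waves $\sqrt{1-k^2}\,e^{-i\theta}$, with $\theta=ke\cdot x-\alpha k^2t$.

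\begin{proposition}
For every admissible $\bar Q$ there is $k_0>0$ such that, if $0<\alpha\le1$ and $0<k\le k_0\alpha$, these waves satisfy
Assumptions \ref{a:wave} and \ref{a:sink}, after $x$ is rescaled to make $k=1$.
\end{proposition}

\begin{proof}
(\emph{Wave trains.}) In polar form the linearization has constant coefficients. With $b=1-k^2$, its dispersion relation is
\[
\lambda=-|\xi|^2-b\pm\sqrt{(b-2ik\alpha\xi_1)^2+4k^2(1+\alpha^2)\xi_1^2}.
\]
The principal root differs from $b-2ik\alpha\xi_1$ by at most $8k^2\xi_1^2/b$. For small $k$ this gives
$\operatorname{Re}\lambda\le-|\xi|^2/2$, a simple zero at $\xi=0$, and group velocity $2k\alpha>0$. So Assumption \ref{a:wave} holds.

(\emph{Scaling.}) Put $X=\alpha kx$, $T=\alpha^2k^2t$ and $u=\sqrt b\exp((1+i\alpha)a+i\Psi/\alpha)$. With $M=2b/(\alpha k)^2$, equation
\eqref{gl} becomes
\begin{equation}\label{polar}
\begin{aligned}
\Psi_T&=\Delta\Psi+|\nabla\Psi|^2+(1+\alpha^2)\nabla a\cdot(2\nabla\Psi+\alpha^2\nabla a),\\
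a_T&=\Delta a+|\nabla a|^2+\alpha^{-2}\big(1-|\nabla\Psi+\alpha^2\nabla a|^2\big)-\tfrac M2(e^{2a}-1).
\end{aligned}
\end{equation}
We perturb from the classical Cole--Hopf solutions of the first equation with $a=0$. Take at least two distinct unit
vectors $e_j$, and set
\[
\vartheta_j=e_j\cdot X+\sigma_j,\quad Z=\sum_je^{-\vartheta_j},\quad\Psi_0=\log Z,\quad\Psi=T+\Psi_0+\phi,\quad
\cK=\Delta+2\nabla\Psi_0\cdot\nabla .
\]
In this proof the gaps are computed from the $\vartheta_j$. Since $\Delta Z=Z$, system \eqref{polar} takes the form
$(\partial_T-\cK)\phi=F_1$, $(\partial_T-\Delta+M)a=F_2$, where
\begin{align*}
F_1&=|\nabla\phi|^2+(1+\alpha^2)\nabla a\cdot(2\nabla\Psi+\alpha^2\nabla a),\\
F_2&=|\nabla a|^2+\alpha^{-2}\big(1-|\nabla\Psi+\alpha^2\nabla a|^2\big)-\tfrac M2(e^{2a}-1-2a).
\end{align*}

(\emph{Weights.}) Call a positive function $W(X)$ \emph{good} if $|\nabla\log W|\le3$ and $\cK W\le-c_2W$, where
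$c_2=\frac18\min_{i\ne j}|e_i-e_j|^2$. Let $\|F\|=\sup|F|/W$, the supremum being over $X$ and over all $T\in\R$ or all $T\le0$.
The maximum principle, interior gradient estimates and the heat kernel give, for large $M$, unique solutions of the two
linear equations in this class, with
\begin{equation}\label{glinv}
\|\phi\|+\|\nabla\phi\|\le C\|F_1\|,\qquad M^{1/2}\|a\|+\|\nabla a\|\le CM^{-1/2}\|F_2\| .
\end{equation}
We have $\cK(y/Z)=(\Delta y-y)/Z$ and $|\frac12(e_i+e_j)|^2\le1-2c_2$. Hence the functions
\[
W_i=Z^{-1}\sum_{j\neq i}e^{-(\vartheta_i+\vartheta_j)/2},\qquad W_*=\sum_iW_i\asymp e^{-g_*/2},
\]
are good. So is $W_*e^{\iota\sqrt{1+|X|^2}}$ for all small $\iota>0$.

(\emph{Existence.}) Use the bounded weight $W_*$, and note that $1-|\nabla\Psi_0|^2=O(e^{-g_*})$. Put $\mathsf k=k/\alpha$, so that
$M^{-1/2}\alpha^{-2}\le C\mathsf k$. In the norm
\[
\|\phi\|+\|\nabla\phi\|+\mathsf k^{-1/2}\big(M^{1/2}\|a\|+\|\nabla a\|\big),
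\]
the estimates \eqref{glinv} show that the fixed point map preserves a ball of radius $C\mathsf k^{1/2}$, and has Lipschitz
constant $O(\mathsf k^{1/2})$ there. For small $\mathsf k$ we get a unique solution $(\phi,a)$. By uniqueness it does not depend on
$T$. The Lipschitz bound uses only the sup-norm bounds valid on this ball. So it also shows:

\smallskip
$(\ast)$ \emph{The system linearized at any $(\phi,a)$ obeying these sup-norm bounds, or an average of such systems, is
uniquely and boundedly solvable with any good weight.}
\smallskip

The derivatives of the coefficients in $(e,\sigma)$ grow at most polynomially in $X$. Apply $(\ast)$ to difference quotients, with
the weights $W_*e^{\iota\sqrt{1+|X|^2}}$ for arbitrarily small $\iota$. By induction, $(\phi,a)$ is smooth in $(e,\sigma)$, and its
derivatives at $X=0$ are bounded uniformly in $\sigma$. Define $S_I(e;\theta)$ as the value of $u$ at $X=0$, $T=0$, for
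$\sigma=\alpha\theta$. By uniqueness, $S_I$ satisfies Assumption \ref{a:sink}(ii), and adding $s$ to all $\theta_j$ multiplies it by
$e^{-is}$.

(\emph{Removing one wave.}) Let primes refer to the solution without the $i$th wave, and put $s=\vartheta_i+\Psi_0'$. Then
$\Psi_0-\Psi_0'=\log(1+e^{-s})$. On $\{s\ge0\}$ we have $W_i\asymp e^{-s/2}$ and $W_*'\le CW_*$. The function
$(1-\chi(s))(\phi-\phi',a-a')$ is therefore $O(W_*)$, and it solves an averaged linearized system with source $O(W_i)$. By $(\ast)$,
used for existence with $W_i$ and for uniqueness with $W_*$, it is $O(W_i)$. This proves Assumption \ref{a:sink}(i).

(\emph{Stability.}) Let $z$ be a solution as in Assumption \ref{a:sink}(iii), written in the variables $(\phi,a)$. It extends to
$T\le0$, where it is $O(e^{-\eta g_*})$ with its gradient. We may take $\eta$ as small as we like. Let $\chi^j$ be a cutoff supported
in $\{g_j=0\}$ and equal to $1$ on the part of this set where $g_*\ge1$. Then $\chi^jz$ solves the linearization about the $j$th
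plane wave, with a source that is $O(W^j)$. Here $W^j=\sum_{i\neq j}e^{(\vartheta_j-\vartheta_i)/2}$ is a good weight for that wave, and
$W^j\asymp W_*$ on $\{g_j=0\}$.

By $(\ast)$ for the plane wave, the solution with this source and zero data at time $T_0$ is $O(W^j)$, uniformly in $T_0$. It
differs from $\chi^jz$ by the free evolution of $\chi^jz(T_0)$. This tends to zero pointwise as $T_0\to-\infty$, by \eqref{sweep} with
$\varrho=\vartheta_j-\min_{i\ne j}\vartheta_i$. Hence $z=O(W_*)$, and $(\ast)$ gives $z=0$.

(\emph{Boundaries.}) If $0\in I$, add for each $j\in I^+$ the mirror wave, with direction $e_j-2(e_j\cdot e_0)e_0$ and phase
$\theta_j-2(e_j\cdot e_0)\theta_0$. All directions are distinct, since $e_j\cdot e_0<0$. By uniqueness the resulting sink is even across
$\{\theta_0=0\}$, so it satisfies the Neumann condition. Property (i) follows by removing all mirror waves, or one wave together
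with its mirror image. Property (iii) follows by even reflection. Finally, for a given $\bar Q$ the number of waves is bounded and
$c_2$ is bounded below. So a single $k_0$ serves for all the sinks required.
\end{proof}

\end{document}
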